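\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\mes}{\operatorname{mes}}
\newcommand{\ds}[1]{\langle #1\rangle}

\begin{document}
\title{Gevrey classes and continuity of the Lyapunov exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Gevrey classes, quasiperiodic Schr\"odinger operators, Lyapunov exponents, plurisubharmonic functions}
\subjclass[2020]{Primary: 37H15, 47B36; secondary: 26E10, 32U05}

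\begin{abstract}
We show that, for almost every frequency $\al\in\T^d$, the Lyapunov exponent of the Schr\"odinger operator with potential $v(x+k\al)$ is continuous in the energy for all $v$ in the Gevrey class $G^s(\T^d)$ if and only if $s\le1+1/d$. In particular, it can be discontinuous in the energy for a fixed $C^\infty$ potential.
\end{abstract}
\maketitle

\section{Introduction}

A \emph{quasiperiodic Schr\"odinger operator} is an operator on $\ell^2(\Z)$ of the form
$$(H_x\xi)_k=-\xi_{k+1}-\xi_{k-1}+v(x+k\al)\xi_k .$$
Here $v$ is a real continuous function on $\T^d=\R^d/\Z^d$, and the numbers $1,\al_1,\dots,\al_d$ are always assumed to be rationally independent. The spectrum of $H_x$ does not depend on $x$. The \emph{Lyapunov exponent} at the energy $E\in\R$ is
$$L(E)=\lim_{n\to\infty}\frac1n\int_{\T^d}\log\|A^E(x+(n-1)\al)\cdots A^E(x)\|\,dx,$$
where
$$A^E(x)=\begin{pmatrix}v(x)-E&-1\\1&0\end{pmatrix}.$$

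The function $L$ is continuous when $v$ is real-analytic \cite{GS,BJ,B}; see \cite{AJS,DK} for analytic cocycles of any size. For $d=1$ and Diophantine frequencies, continuity in the Gevrey classes $G^s$ with $s<2$ is due to Klein \cite{K1} and to Cheng, Ge, You and Zhou \cite{CGYZ}. Klein also treated arbitrary $s$ for large potentials satisfying a transversality condition \cite{K1,K2}. In the other direction, for $d=1$ and $\al$ of bounded type, Wang and You \cite{WY} found that the exponent is a discontinuous function \emph{of the potential} in $C^\infty$. Ge, Wang, You and Zhao \cite{GWYZ} extended this to $G^s$ with $s>2$. Discontinuity in the energy is known for limit-periodic potentials \cite{J,DGK}.

As far as we know, these works and their sequels leave three questions open. Is $L(E)$ continuous for a fixed smooth $v$? What happens when $s=2$? Where is the threshold when $d>1$? The following theorem answers all three.

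\begin{Theorem}\label{T:main}
Let $d\ge1$. For almost every $\al\in\T^d$, and for every badly approximable $\al$, the function $E\mapsto L(E)$ is continuous for all real $v\in G^s(\T^d)$ if and only if $s\le1+1/d$.
\end{Theorem}

Each half holds in a stronger form. The arithmetic terms used below, including the full measure condition (D), are explained in Section \ref{S:def}.

\begin{Theorem}\label{T:cont}
Let $\al$ satisfy {\rm (D)}. Let $A^{(\nu)}:\T^d\to GL(m,\R)$ be a bounded sequence in $G^{1+1/d}$ which converges uniformly to $A:\T^d\to GL(m,\R)$. Then all Lyapunov exponents of $A^{(\nu)}$ converge to those of $A$.
\end{Theorem}

\begin{Theorem}\label{T:ex}
Let $\al$ be nonsingular and Diophantine with exponent $\mu$, and let $s>1+\mu$. Then there is a real $v\in G^s(\T^d)$ such that $0$ lies in the spectrum and the restriction of $L$ to the spectrum is discontinuous at $0$.
\end{Theorem}

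When $d=1$, Theorem \ref{T:ex} gives a $C^\infty$ example for every Diophantine frequency.

Craig and Simon \cite{CS} proved that the integrated density of states $\mathcal N$ is always log-H\"older continuous. This is optimal for limit-periodic potentials \cite{KG}. Our example shows that it is optimal for smooth quasiperiodic ones too.

\begin{Corollary}\label{C:ids}
For the potential constructed in Theorem \ref{T:ex} there are $c>0$ and arbitrarily short intervals $[E,E']$ with
$$\mathcal N(E')-\mathcal N(E)\ge\frac c{|\log(E'-E)|}.$$
\end{Corollary}

The proof of Theorem \ref{T:cont} adapts the idea by which Coman, Levenberg and Poletsky \cite{CLP} showed that functions on the circle of Gevrey order just below $2$ have pluripolar graphs. They replace the function by trigonometric polynomials of degree $D$ which stay bounded on annuli of width slightly more than $D^{-1/2}$. They then put poles at the roots of unity and compare their combined effect with a bound for the total mass. We use annuli of the same critical width, or tubes when $d>1$, and an orbit of the rotation takes the place of the roots of unity. If the norm of a transfer matrix is too small on one ball, it is too small on many disjoint translates of that ball. The bound for the total mass, which is a Monge--Amp\`ere mass in \cite{CLP} and an $L^1$ norm here, comes from Furman's uniform ergodic theorem.

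Section \ref{S:ld} turns this into a criterion for large deviations (Theorem \ref{T:ld}). Polynomial approximation of Gevrey cocycles goes back to \cite{K1}, and the passage from an $L^1$ bound to an exponential one goes back to \cite{BGS}. In Section \ref{S:crit} we prove Theorem \ref{T:cont} by carrying the hypothesis of the criterion from scale to scale with the avalanche principle of \cite{GS}. The point is that every constant depends only on ratios of scales. Theorem \ref{T:ex} and Corollary \ref{C:ids} are proved in Section \ref{S:ex}. From \cite{WY}, which builds on \cite{Y}, we take the idea of a resonance that is flat at one point. We prescribe the effective potential near this point, in the spirit of \cite{Cr}, and give it infinitely many plateaus at different energies. The estimates use windows around resonant sites as in \cite{FSW}, but we carry them out in a Banach algebra of jets.

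\section{Basic definitions and facts}\label{S:def}

A smooth function belongs to the \emph{Gevrey class} $G^s$ if, for some $R$,
\begin{equation}\label{e:gev}
|\partial^\beta f|\le R^{|\beta|+1}\beta!^s\quad\text{for all multi-indices }\beta.
\end{equation}
A family is \emph{bounded} in $G^s$ if one $R$ serves for all its members. On $\T^d$, condition \eqref{e:gev} implies
\begin{equation}\label{e:four}
|\widehat f(k)|\le C_1\exp(-c_1|k|^{1/s}),\quad k\in\Z^d,
\end{equation}
where $c_1,C_1>0$ depend only on $d,s,R$.

Let $\ds x$ be the Euclidean distance from a point of $\R^d$, or of $\R$, to the integer lattice. The frequency $\al$ is \emph{Diophantine with exponent $\mu$} if $\ds{k\al}\ge ck^{-\mu}$ for some $c>0$ and all integers $k\ge1$. Dirichlet's theorem forces $\mu\ge1/d$, and $\al$ is \emph{badly approximable} if one can take $\mu=1/d$. It is \emph{nonsingular} if there are $c>0$ and arbitrarily large $q$ such that $\ds{k\al}\ge cq^{-1/d}$ for $0<k\le q$. For $d=1$, continued fractions show that every irrational number is nonsingular.

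We say that $\al$ satisfies (D) if there are $c_0>0$ and an infinite set $\cQ$ of positive integers such that, for all $q\in\cQ$ and all real $T\ge2$,
\begin{align}
\ds{k\al}&\ge\frac{c_0}{(Tq)^{1/d}\log^2T},&&k\in\Z,\ 0<k\le Tq,\label{e:D1}\\
\ds{k\cdot\al}&\ge\frac{c_0}{Tq\log^2T},&&k\in\Z^d,\ 0<|k|^d\le Tq.\label{e:D2}
\end{align}
This is a variant of the recurrent Diophantine condition of \cite{AK}.

\begin{Lemma}\label{L:D}
Condition {\rm (D)} holds for almost every $\al$ and for every badly approximable $\al$. It implies that $\al$ is nonsingular and Diophantine with every exponent $\mu>1/d$.
\end{Lemma}

\begin{proof}
Fix $q$ and $c_0<1$. Summing over $k$, we find that the set of $\al$ which violate \eqref{e:D1} or \eqref{e:D2} for some $T\in[2^i,2^{i+1}]$ has measure at most $Cc_0/i^2$, where $C$ depends only on $d$. So both inequalities hold for all $T\ge2$ outside a set of measure at most $2Cc_0$. By Fatou's lemma they hold for infinitely many $q$ on a set of measure at least $1-2Cc_0$. Now let $c_0\to0$.

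For badly approximable $\al$, \eqref{e:D1} is clear and \eqref{e:D2} follows from the transference theorem \cite[Ch.~V]{Ca}. The last two assertions follow from \eqref{e:D1}, by fixing $T$ and by fixing $q$, respectively.
\end{proof}

Thus Theorem \ref{T:main} is a consequence of Theorems \ref{T:cont} and \ref{T:ex}.

For a continuous \emph{cocycle} $B:\T^d\to GL(m,\R)$ we put
$$B_n(x)=B(x+(n-1)\al)\cdots B(x),\qquad u_n(x)=\frac1n\log\|B_n(x)\|,$$
$$L_n=\int_{\T^d}u_n\,dx,\qquad \eps_n=\max u_n-L_n.$$
The top Lyapunov exponent is $L(B)=\lim L_n=\inf L_n$. The exponents $\lambda_1\ge\dots\ge\lambda_m$ are given by $\lambda_1+\dots+\lambda_k=L(\wedge^kB)$.

Furman \cite{F} proved that $\max u_n\to L(B)$, so that $\eps_n\to0$. Together with submultiplicativity this gives the following. If $\Lambda>L(A)$, then there is $M\ge1$ such that
\begin{equation}\label{e:furman}
\|B_n(x)\|\le Me^{n\Lambda}\quad\text{for all }n\ge0,\ x\in\T^d,
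\end{equation}
whenever $B$ is uniformly close enough to $A$. In particular, $L$ is upper semicontinuous.

We use the \emph{avalanche principle} of \cite{GS} in the form proved in \cite[Ch.~2]{DK}. There are constants $c,C>0$ with the following property. Let $0<\epsilon<1$ and $0<\kappa\le c\epsilon^2$. Suppose that $g_0,\dots,g_{p-1}\in GL(m,\R)$ satisfy $\|\wedge^2g_i\|\le\kappa\|g_i\|^2$ for $0\le i<p$, and $\|g_ig_{i-1}\|\ge\epsilon\|g_i\|\|g_{i-1}\|$ for $0<i<p$. Then
\begin{equation}\label{e:AP}
\Big|\log\|g_{p-1}\cdots g_0\|+\sum_{i=1}^{p-2}\log\|g_i\|-\sum_{i=1}^{p-1}\log\|g_ig_{i-1}\|\Big|\le\frac{Cp\kappa}{\epsilon^2}.
\end{equation}

We also need two standard facts about plurisubharmonic (psh) functions. If $U(x+iy)$ is continuous, psh and $\Z^d$-periodic on the tube $|y|<\rho$, then its maximum and its mean in $x$ are convex functions of $y$. If $|U|\le C$, each of these two functions $F$ therefore satisfies
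\begin{equation}\label{e:convex}
F(y)\le F(0)+2C|y|/\rho .
\end{equation}
The second fact is a form of Cartan's estimate.

\begin{Lemma}\label{L:cartan}
Let $V\le0$ be psh on the ball of radius $4r$ in $\C^d$ centered at $x_0\in\R^d$, and let $V(x_0)\ge-M$, where $M\ge1$. Then
$$\mes\{x\in\R^d:\,|x-x_0|\le r,\ V(x)<-t\}\le Ce^{-ct}r^d,$$
where $c,C>0$ depend only on $d$ and $M$.
\end{Lemma}

\begin{proof}
Assume that $x_0=0$ and $r=1$. By polar coordinates in $\R^d$ it suffices to treat $d=1$. Then $V$ is the sum of a nonpositive harmonic function and the Green potential of its Riesz measure. Let $\nu$ be the part of this measure in the disk $|w|<2$. The value at $0$ shows that $\nu$ has mass at most $M/\log2$. The remaining terms form a nonpositive harmonic function in that disk, which is at least $-3M$ on $[-1,1]$ by Harnack's inequality. Hence
$$V(x)\ge-3M+\int\log\frac{|x-w|}5\,d\nu(w),\quad x\in[-1,1].$$
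Take $c=(\log2)/(2M)$. Jensen's inequality and the integrability of $|x-w|^{-1/2}$ give $\int_{-1}^1e^{-cV}dx\le C$, and the lemma follows.
\end{proof}

\section{A criterion for large deviations}\label{S:ld}

In this section and the next, $s=1+1/d$. Fix $R\ge2$. Let $\cA$ be the set of cocycles $B$ whose entries satisfy \eqref{e:gev} and for which $\|B^{\pm1}\|\le R$. Positive constants $c,C$ may change from line to line, but they depend only on $d,m,R$ and $c_0$. For $B\in\cA$ we have
\begin{equation}\label{e:inv}
|u_n|\le\log R,\qquad|u_n(x+\al)-u_n(x)|\le\frac{2\log R}n.
\end{equation}

\begin{Lemma}\label{L:ext}
For $B\in\cA$ and $n\ge1$ there is a continuous, periodic, psh function $U_n$ on the tube $|y|<\rho_n=cn^{-1/d}$ such that $|U_n|\le C$ on the tube and $|U_n-u_n|\le e^{-n}$ on $\R^d$.
\end{Lemma}

\begin{proof}
Let $P$ be the sum of the terms with $|k|\le D=(Kn)^s$ in the Fourier series of $B$. Put
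$$\rho_n=\frac{c_1}{4\pi}D^{1/s-1}=\frac{c_1}{4\pi}(Kn)^{-1/d}.$$
If $|k|\le D$ and $|y|<\rho_n$, then $2\pi|k||y|\le c_1|k|^{1/s}/2$. By \eqref{e:four}, $\|P\|\le C_2$ on the tube and $\|P-B\|\le C_2e^{-c_1Kn/2}$ on $\R^d$, where $C_2\ge R$ does not depend on $K$ or $n$. If $K$ is a large constant, then on $\R^d$ the $n$-fold products satisfy
$$\|P_n-B_n\|\le nC_2^ne^{-c_1Kn/2}\le\tfrac12e^{-n}R^{-n}\le\tfrac12e^{-n}\|B_n\|.$$
So we may take $U_n=\max\{n^{-1}\log\|P_n\|,-\log R\}$.
\end{proof}

The width $\rho_n$ is comparable to the spacing of $n$ evenly spread points in $\T^d$. This is why the constants in the next theorem do not depend on $n$.

\begin{Theorem}\label{T:ld}
There is a constant $\eta_0>0$ with the following property. Let $B\in\cA$ and $e^{-n}\le\eta\le\eta_0$. Suppose that
\begin{enumerate}
\item $\ds{k\al}>\eta n^{-1/d}$ for $0<k\le n$;
\item $\eps_n\le\eta^{d+3}$.
\end{enumerate}
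Then $\mes\{u_n<L_n-t\}\le Ce^{-ct/\eta}$ for all $t>0$.
\end{Theorem}

\begin{proof}
The function $w=\max u_n-u_n$ is nonnegative and has total mass $\eps_n$. Let $X\subset\T^d$ be a closed ball of radius $r=\eta n^{-1/d}/2$. Suppose that $w\ge\eta$ on all of $X$. By \eqref{e:inv}, $w\ge\eta/2$ on $X+k\al$ for $0\le k\le c\eta n$. These balls are disjoint by (1). Hence
$$\eps_n\ge c\eta^2nr^d\ge c\eta^{d+2},$$
which contradicts (2) if $\eta_0$ is small. So $X$ contains a point $x_0$ with $w(x_0)<\eta$.

For small $\eta_0$ the complex ball of radius $8r$ about $x_0$ lies in the tube of Lemma \ref{L:ext}. On this ball, \eqref{e:convex} gives
$$U_n-\max u_n\le e^{-n}+Cr/\rho_n\le C_3\eta,$$
with a constant $C_3\ge1$. Thus $V=(U_n-\max u_n)/\eta-C_3$ is nonpositive there, and $V(x_0)\ge-C_3-2$. At real points where $u_n<L_n-t$ we have $V<-t/\eta$. By Lemma \ref{L:cartan}, such points fill a subset of $X$ of measure at most $Ce^{-ct/\eta}r^d$. It remains to cover $\T^d$ by at most $Cr^{-d}$ balls $X$.
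\end{proof}

\section{Gevrey cocycles of the critical order}\label{S:crit}

Throughout this section $\al$ satisfies (D). To recover hypothesis (2) at a later scale we need an upper bound for $u_N$.

\begin{Lemma}\label{L:upper}
Let $B\in\cA$ and $q\in\cQ$, and let $T\ge2$ be an integer. If $N\ge T^3q$, then
$$\max u_N\le L_{T^2q}+CT^{-1/(4d)}.$$
\end{Lemma}

\begin{proof}
Put $n=T^2q$, $h=T^{-1/(4d)}$ and $r=h\rho_n$. Cut the product $B_N$ into blocks of length $n$, and average over the $n$ possible positions of the first cut. This gives
\begin{equation}\label{e:sub}
u_N(x)\le\frac1N\sum_{k=0}^{N-1}u_n(x+k\al)+\frac{Cn}N.
\end{equation}
Let $F(x)$, $x\in\R^d$, be the average of $U_n(x+rz)$ against a fixed smooth radial probability density supported in the unit ball of $\C^d$. Then $F\ge U_n$, $|F|\le C$ and $|\nabla F|\le C/r$. By \eqref{e:convex},
$$\int_{\T^d}F\,dx\le L_n+e^{-n}+Ch.$$
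By Jackson's theorem, $F-\int F$ lies within $Ch$ of a trigonometric polynomial $Q$ of mean zero whose frequencies satisfy $|k|\le1/(hr)$. In particular $|Q|\le C$. Since $(hr)^{-d}\le CT^{5/2}q$, it follows from \eqref{e:D2} that these frequencies satisfy
$$\ds{k\cdot\al}\ge\gamma:=\frac c{T^{5/2}q\log^2T}.$$

We bound the orbit sums of $Q$ as in Bohr's inequality. Choose a smooth function $b$ on $\R/\Z$ which equals $(e^{2\pi it}-1)^{-1}$ for $\ds t\ge\gamma$, vanishes for $\ds t\le\gamma/2$, and satisfies $|b|\le C/\ds t$ and $|b'|\le C/\ds t^2$. Then $\|b\|_2\le C\gamma^{-1/2}$ and $\|b'\|_2\le C\gamma^{-3/2}$. Applying the Cauchy--Schwarz inequality separately for $|l|\le1/\gamma$ and $|l|>1/\gamma$, we get $\sum_l|\widehat b(l)|\le C/\gamma$. The function $g(x)=\sum_l\widehat b(l)Q(x+l\al)$ therefore satisfies $|g|\le C/\gamma$, and comparison of Fourier coefficients shows that $g(x+\al)-g(x)=Q(x)$. Hence
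$$\Big|\frac1N\sum_{k=0}^{N-1}Q(x+k\al)\Big|\le\frac C{N\gamma}\le\frac{C\log^2T}{T^{1/2}}\le Ch.$$
The lemma follows by inserting these estimates in \eqref{e:sub}.
\end{proof}

\begin{Proposition}\label{P:gap}
Let $A\in\cA$ satisfy $\Gamma=\lambda_1(A)-\lambda_2(A)>0$, and let $0<\delta\le\Gamma/20$. Then $L(B)\ge L(A)-\delta$ for all $B\in\cA$ which are uniformly close enough to $A$.
\end{Proposition}

\begin{proof}
By \eqref{e:furman} there is $n_0$ such that
\begin{equation}\label{e:wedge}
\|\wedge^2B_n(x)\|\le e^{n(2L(A)-\Gamma+\delta)}
\end{equation}
for $n\ge n_0$, all $x$, and all $B$ near $A$. Consider such a $B\in\cA$ and a number $q\in\cQ$ with $q\ge n_0$. Put $\theta=1/(13d)$. We call an integer $T$ \emph{good} if, for $n=Tq$,
$$\eps_n\le T^{-\theta},\qquad\eps_{2n}\le T^{-\theta},\qquad L_n-L_{2n}\le T^{-\theta}.$$

We claim that there is $T_*$, depending only on $d,m,R,c_0,\delta$ and in particular not on $q$, with the following property. If $T\ge T_*$ is good and $L_{Tq}\ge L(A)-\delta$, then $T^3$ is good and
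\begin{equation}\label{e:step}
L_{T^3q}\ge L_{Tq}-3T^{-\theta}.
\end{equation}

Let $n=Tq$ and $\eta=T^{-\theta/(d+3)}$. For large $T$ we have $T^{-\theta}\le\delta$, and \eqref{e:D1} shows that Theorem \ref{T:ld} applies to both $n$ and $2n$. So the inequalities
\begin{equation}\label{e:goodx}
u_n(x)\ge L_n-\delta,\qquad u_{2n}(x)\ge L_{2n}-\delta
\end{equation}
hold outside a set of measure at most $Ce^{-c\delta/\eta}\le T^{-3}$. Suppose that $x$ satisfies \eqref{e:goodx}. Using \eqref{e:wedge} and $\max u_n\le L_{2n}+2\delta$, we get
$$\frac{\|\wedge^2B_n(x)\|}{\|B_n(x)\|^2}\le e^{-n(\Gamma-5\delta)},\qquad
\frac{\|B_{2n}(x)\|}{\|B_n(x+n\al)\|\,\|B_n(x)\|}\ge e^{-6\delta n}.$$

Let $T\le p\le2T^2$. Outside a set of measure at most $2/T$, all the points $x+in\al$ with $0\le i<p$ satisfy \eqref{e:goodx}. For such $x$, \eqref{e:AP} applies to $g_i=B_n(x+in\al)$, with $\kappa/\epsilon^2\le e^{-3\delta n}\le1/T$. We divide \eqref{e:AP} by $pn$ and integrate, using the first bound in \eqref{e:inv} on the exceptional set. The result is
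$$|L_{pn}+L_n-2L_{2n}|\le C/T.$$
Taking $p=T,T^2,2T^2$, we see that $L_{T^2q}$, $L_{T^3q}$ and $L_{2T^3q}$ all lie within $C/T$ of $2L_{2n}-L_n$. This gives \eqref{e:step}. Together with Lemma \ref{L:upper}, it also bounds each of $\eps_{T^3q}$, $\eps_{2T^3q}$ and $L_{T^3q}-L_{2T^3q}$ by $CT^{-1/(4d)}$. This is at most $T^{-3\theta}$ for large $T$, and the claim is proved.

Now fix an integer $T_0\ge T_*$ such that the numbers defined by $T_{j+1}=T_j^3$ satisfy $3\sum_{j\ge0}T_j^{-\theta}\le\delta/2$. Only then do we choose $q$. For the cocycle $A$, both $\eps_n$ and $L_n-L_{2n}$ tend to $0$. So for a large $q\in\cQ$ the number $T_0$ is good for $A$, with strict inequalities. For $B$ close to $A$ it remains good, and $L_{T_0q}(B)\ge L(A)-\delta/2$. By induction, every $T_j$ is good for $B$ and
$$L_{T_jq}(B)\ge L(A)-\frac\delta2-3\sum_{i<j}T_i^{-\theta}\ge L(A)-\delta.$$
Letting $j\to\infty$ completes the proof.
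\end{proof}

We can now prove Theorem \ref{T:cont}.

\begin{proof}
Put $F(k)=L(\wedge^kA)$ and $F_\nu(k)=L(\wedge^kA^{(\nu)})$ for $0\le k\le m$. These are concave functions of $k$, and $\limsup F_\nu(k)\le F(k)$. Clearly $F_\nu(k)\to F(k)$ for $k=0$ and $k=m$. If $\lambda_k(A)>\lambda_{k+1}(A)$, then the two largest exponents of $\wedge^kA$ are distinct. For a suitable $R$, Proposition \ref{P:gap} applies to the $k$-th exterior powers and gives $F_\nu(k)\to F(k)$. Between two consecutive indices of these kinds, $F$ is affine and $F_\nu$ lies above its chord. Hence $F_\nu(k)\to F(k)$ for all $k$.
\end{proof}

\section{Gevrey potentials above the critical order}\label{S:ex}

Theorem \ref{T:ex} and Corollary \ref{C:ids} both come from the next proposition. It provides approximate eigenfunctions whose energy stays exactly the same while $x$ moves in a ball.

\begin{Proposition}\label{P:ex}
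Let $\al$ and $s$ be as in Theorem \ref{T:ex}. There exist a real $v\in G^s(\T^d)$, a constant $c_*>0$, energies $E_j\to0$, integers $N_j\to\infty$ and balls $Y_j\subset\T^d$, indexed by an infinite set $\cJ$, such that:
\begin{enumerate}
\item $N_j\mes Y_j\ge c_*$, and the balls $Y_j+k\al$, $0\le k\le4N_j$, are disjoint;
\item for each $x\in Y_j$ there is a real sequence $\xi$ supported in $[-N_j,N_j]$ with $\xi_0=1$, $|\xi_{\pm N_j}|\le e^{-N_j}$, and $(H_x\xi)_k=E_j\xi_k$ for $|k|\le N_j$.
\end{enumerate}
\end{Proposition}

We postpone the construction and first deduce Theorem \ref{T:ex} and Corollary \ref{C:ids}.

\begin{proof}
Write $N=N_j$ and $I_j=[E_j-2e^{-N},E_j+2e^{-N}]$. The sequence in (2) satisfies $\|(H_x-E_j)\xi\|\le\sqrt2\,e^{-N}\|\xi\|$. So $I_j$ meets the spectrum, and therefore $0$ lies in the spectrum.

Every orbit visits $Y_j$ with frequency $\mes Y_j$, at times more than $4N$ apart. Each visit gives a translate of a sequence as in (2). These translates have disjoint supports, and so do their images under $H_x-E_j$. By the min-max principle, the restriction of $H_x$ to an interval of length $n$ has at least $n\mes Y_j-o(n)$ eigenvalues within $\sqrt2\,e^{-N}$ of $E_j$. So the density of states gives $I_j$ mass at least $c_*/N$. This proves Corollary \ref{C:ids}.

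Let $\Lambda=L(0)+c_*/8>0$. By \eqref{e:furman}, $\|A^E_n\|\le Me^{n\Lambda}$ for all $n$ and all $E$ near $0$. For $x\in Y_j$ put
$$P=A^{E_j}_{N+1}(x-N\al),\qquad Q=A^{E_j}_N(x+\al).$$
By (2), $P$ maps $(\xi_{-N},0)$ to $(\xi_1,1)$, and $Q$ maps $(\xi_1,1)$ to $(0,\xi_N)$. Let $w$ be the unit vector in the direction of $(\xi_1,1)$, and let $w^\perp$ be its rotation by $\pi/2$. Then $|Qw|\le e^{-N}$. Since $\det P=1$, also $|P^{\mathsf T}w^\perp|=|P^{-1}w|\le e^{-N}$. Inserting the projections on $w$ and $w^\perp$ between $Q$ and $P$, we obtain
$$\|QP\|\le e^{-N}(\|P\|+\|Q\|)\le2Me^{(N+1)\Lambda-N}.$$
A telescoping sum shows that replacing $E_j$ by any $E\in I_j$ changes this product by at most $2(2N+1)M^2e^{2N\Lambda-N}$. Thus, for large $j$,
$$\|A^E_{2N+1}(x-N\al)\|\le e^{(2N+1)\Lambda-N/2},\qquad x\in Y_j,\ E\in I_j.$$

Cut an orbit of length $n$ into the $\nu$ complete segments of length $2N+1$ centered at visits to $Y_j$, and at most $\nu+1$ other segments. This gives $\|A_n^E\|\le M^{\nu+1}e^{n\Lambda-\nu N/2}$. Since $\nu/n\to\mes Y_j$, we conclude that
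$$L(E)\le\Lambda-(N/2-\log M)\mes Y_j\le L(0)-c_*/8$$
for all $E\in I_j$ and all large $j$. Theorem \ref{T:ex} follows.
\end{proof}

The rest of the section is devoted to Proposition \ref{P:ex}. Choose numbers $a,b$, and then $\sigma\in(1,s)$ and $\kappa\in(0,a)$, such that
$$\frac1{s-1}<a<b<\frac1\mu\le d,\qquad
a':=\max\Big\{a-\kappa,\ \frac{1+\kappa}{s-\sigma}\Big\}<a.$$
Put $t_j=2^{-j}$. The index $j$ will run over $j\ge J$, where $J$ is taken as large as the estimates below require. Constants $c,C$ may now depend on $\al$, on the numbers just chosen and on the cutoff functions below, but not on $j$ or $J$. We need three elementary lemmas.

The first one concerns jets. For a function $f$ which is smooth near $x$, let
$$\|f\|_x=\sum_\beta\frac{|\partial^\beta f(x)|}{\beta!^s}.$$
By the Leibniz rule this norm is submultiplicative. So the complex formal Taylor series of finite norm form a commutative Banach algebra $\cB$ with unit. If $\sup_x\|f\|_x<\infty$, then $f\in G^s$.

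Fix $\chi,\psi\in G^\sigma(\R^d)$ with values in $[0,1]$. We require that $\chi=1$ for $|x|\le5/4$ and $\chi=0$ for $|x|\ge3/2$, and that $\psi$ is supported in $\{3/2<|x|<2\}$ and equals $1$ on some ball. We regard $\chi_j(x)=\chi(x/t_j)$ and $\psi_j(x)=\psi(x/t_j)$ as functions on $\T^d$.

\begin{Lemma}\label{L:jets}
Let $K_j=\exp(Ct_j^{-a'})$, with $C$ large. Then, for all $x$ and all integers $p\ge0$,
$$\|\chi_j\|_x\le2K_j,\qquad\|\psi_j^p\|_x\le2^pK_j,$$
$$\|\exp(\pm t_j^{-a}\chi_j)\|_x\le K_j\exp(\pm t_j^{-a}\chi_j(x)).$$
\end{Lemma}

\begin{proof}
Let $r=t_j^{1+\kappa}$. The norm $\|f\|'_x=\sum_\beta r^{|\beta|}|\partial^\beta f(x)|/\beta!^\sigma$ is also submultiplicative, and
$$\|f\|_x\le\|f\|_x'\,\sup_\beta\frac{r^{-|\beta|}}{\beta!^{s-\sigma}}\le\|f\|'_x\exp(Cr^{-1/(s-\sigma)})\le\|f\|'_x\exp(Ct_j^{-a'}).$$
Since $\chi,\psi\in G^\sigma$, both $\|\chi_j-\chi_j(x)\|_x'$ and $\|\psi_j-\psi_j(x)\|_x'$ are at most $Ct_j^\kappa\le1$. Hence $\|\chi_j\|_x'\le2$, $\|\psi_j^p\|'_x\le2^p$, and
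$$\big\|\exp\big(\pm t_j^{-a}(\chi_j-\chi_j(x))\big)\big\|'_x\le\exp(Ct_j^{\kappa-a})\le\exp(Ct_j^{-a'}).$$
The three estimates follow.
\end{proof}

The second lemma selects the lengths of our windows. By the Diophantine condition, for $i\ge J$,
\begin{equation}\label{e:return}
k\ne0,\ \ds{k\al}\le16t_i\quad\Longrightarrow\quad|k|\ge ct_i^{-1/\mu}>10t_i^{-b}.
\end{equation}
We call a positive integer $n$ \emph{admissible} if $|k-n|>3t_i^{-b}$ whenever $i\ge J$, $k\ne0$ and $\ds{k\al}\le4t_i$. By symmetry, $|k+n|>3t_i^{-b}$ then holds as well.

\begin{Lemma}\label{L:adm}
Every interval $[N,2N]$ with $N\ge t_J^{-b}$ contains an admissible integer.
\end{Lemma}

\begin{proof}
By \eqref{e:return}, a pair $(i,k)$ can exclude a point of $[N,2N]$ only if $0<k\le3N$. For fixed $i$, the integers $k$ with $\ds{k\al}\le4t_i$, including $k=0$, are at least $ct_i^{-1/\mu}$ apart. So at most $CNt_i^{1/\mu}$ of them lie in $(0,3N]$, and each excludes at most $7t_i^{-b}$ integers. The total number excluded is at most $CN\sum_{i\ge J}t_i^{1/\mu-b}\le N/2$.
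\end{proof}

Fix admissible integers $n_j\in[t_j^{-b},2t_j^{-b}]$. We call an admissible integer $n$ \emph{$j$-admissible} if $\ds{k\al}>16t_j$ for $0<k\le n$. By \eqref{e:return}, all of $n_J,\dots,n_j$ are $j$-admissible.

Since $\al$ is nonsingular, there are arbitrarily large $q$ such that $\ds{k\al}\ge cq^{-1/d}$ for $0<k\le q$. Given such a $q$, let $j$ be the least integer with $16t_j<cq^{-1/d}$, and choose an admissible $N_j\in[q/8,q/4]$. As $b<d$, in this way we obtain an infinite set $\cJ$ of indices $j>J$ for which
\begin{equation}\label{e:Nj}
N_j>n_j,\qquad N_jt_j^d\ge c,\qquad\ds{k\al}>16t_j\quad\text{for }0<k\le4N_j.
\end{equation}

The third lemma is about Green functions. Let $I=[p,p']$ be an interval of integers. Consider a tridiagonal matrix indexed by $I$, with entries of $\cB$ on the diagonal and $-1$ next to the diagonal. If it has an inverse $G$ over $\cB$, we call $I$ \emph{invertible} and put
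$$g^-(I)=G(p,p),\qquad g^+(I)=G(p',p'),\qquad\tau(I)=G(p,p').$$
Suppose that $I'$ immediately follows $I$, that both are invertible, and that $z=1-g^+(I)g^-(I')$ is invertible. Block inversion shows that $I\cup I'$ is invertible, with
\begin{equation}\label{e:glue}
\tau(I\cup I')=\frac{\tau(I)\tau(I')}z,\qquad g^-(I\cup I')=g^-(I)+\frac{\tau(I)^2g^-(I')}z.
\end{equation}

\begin{Lemma}\label{L:chain}
Let $\gamma\ge0$, and let $I$ be the union of consecutive invertible intervals $I_1,\dots,I_p$ with
$$\|g^\pm(I_l)\|\le\tfrac14,\qquad\|\tau(I_l)\|\le\tfrac12e^{-\gamma|I_l|},$$
where $|I_l|$ is the number of points in $I_l$. Then $I$ is invertible, $\|\tau(I)\|\le e^{-\gamma|I|}$, and
$$\|g^-(I)-g^-(I_1)\|\le\|\tau(I_1)\|^2,\qquad\|g^+(I)-g^+(I_p)\|\le\|\tau(I_p)\|^2.$$
\end{Lemma}

\begin{proof}
We use induction on $p$. The interval $I'=I_2\cup\dots\cup I_p$ has $\|g^-(I')\|\le1/2$. So \eqref{e:glue} applies to $I_1$ and $I'$, with $\|z^{-1}\|\le2$. This gives the bounds for $\tau$ and $g^-$. The bound for $g^+$ follows by reflection.
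\end{proof}

\begin{proof}[Proof of Proposition \ref{P:ex}]
We put $v=100$ on $\{\ds x>2t_J\}$ and define $v$ successively on the shells
$$\Omega_j=\{t_j<\ds x\le2t_j\},\qquad j\ge J.$$
Given $x\in\T^d$ and $E\in\C$, we use the notation above for the matrix whose $k$-th diagonal entry is the jet of $v-E$ at $x+k\al$. If $[1,n]$ and $[-n,-1]$ are invertible, we set
$$S_n(x,E)=g^-([1,n])+g^+([-n,-1]).$$
This is the jet at $x$ of the smooth function given by the same formula with numerical matrices, and we denote that function by $S_n$ too. It is real for real $E$.

For $\ds x\le4t_J$, the function $S_{n_J}(x,0)$ involves only the value $v=100$. So it is a constant, which lies in $(0,1)$. Define
$$E_J=100-S_{n_J}(0,0),\qquad E_{j+1}=E_j\exp(-t_j^{-a}).$$
Then $E_j\ge\exp(-Ct_j^{-a})$. Put $e_J=1$, $e_j=\min\{1,E_{j-1}\}$ for $j>J$, and $\gamma_j=1+1/j$. Along with the construction we prove two statements.

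\smallskip
$(\mathrm A_j)$ \emph{Let $\ds x\le4t_j$ and $|E|\le e_j$. If $n$ is $j$-admissible, then $[1,n]$ and $[-n,-1]$ are invertible, with $\|g^\pm\|\le1/50$ and $\|\tau\|\le e^{-\gamma_jn}$. If $n'>n$ is also $j$-admissible, then $\|S_{n'}(x,E)-S_n(x,E)\|\le2e^{-2n}$.}

\smallskip
$(\mathrm B_j)$ \emph{Let $x\in\Omega_j$ and $|E|\le E_{j+2}$. Then $W=[-n_j,n_j]$ is invertible, with $\|g^\pm(W)\|\le1/4$ and $\|\tau(W)\|\le\frac12e^{-\gamma_{j+1}|W|}$.}

\smallskip
\emph{Step 1.} Suppose that $v$ is defined on $\Omega_i$ and that $(\mathrm B_i)$ holds for all $J\le i\le j-3$. We show that $(\mathrm A_j)$ holds. By symmetry it is enough to consider $[1,n]$.

For $1\le k\le n$ we have $\ds{x+k\al}>12t_j$. So either $\ds{x+k\al}>2t_J$, in which case we call the site $k$ \emph{regular}, or $x+k\al\in\Omega_i$ for some $i\le j-3$. In the second case we say that $k$ has \emph{level} $i$, and we attach to it the window $W_k=[k-n_i,k+n_i]$. Then $\ds{k\al}\le4t_i$. By \eqref{e:return} and the admissibility of $n$, we have $W_k\subset[2,n-1]$.

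Suppose that two distinct sites $k,k'$ have levels $i\ge i'$. Then $\ds{(k'-k)\al}\le4t_{i'}$. Since $n_i$ is admissible, $W_{k'}$ contains neither endpoint of $W_k$. So any two windows are nested or disjoint. It follows that $[1,n]$ is tiled by maximal windows and single regular sites, and that the first and last tiles are regular sites.

A regular site has $g^\pm=\tau=1/(100-E)$, of norm at most $1/99\le e^{-2}/2$. A window of level $i$ satisfies $(\mathrm B_i)$, because $|E|\le E_{j-1}\le E_{i+2}$. Since $\gamma_j\le\gamma_{i+1}$ and $\gamma_j\le2$, Lemma \ref{L:chain} applies with $\gamma=\gamma_j$. This gives the first assertion of $(\mathrm A_j)$.

In the tiling of $[1,n']$ no window contains the admissible integer $n$. So $[n+1,n']$ is a union of tiles, and $\|g^-([n+1,n'])\|\le1/2$ by Lemma \ref{L:chain}. Now \eqref{e:glue} gives $\|g^-([1,n'])-g^-([1,n])\|\le e^{-2n}$, and the second assertion follows.

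\smallskip
\emph{Step 2.} Suppose that $v$ is defined on $\Omega_i$ and that $(\mathrm B_i)$ holds for all $J\le i<j$. We define $v$ on $\Omega_j$. By Step 1, $(\mathrm A_i)$ holds for all $i\le j+1$.

Let $\ds x\le4t_j$. The $\cB$-valued holomorphic function $S_{n_J}(x,\cdot)$ is bounded by $1/25$ on $|E|\le1$. For $J<i\le j$, the difference $S_{n_i}-S_{n_{i-1}}$ is bounded by $2\exp(-2t_{i-1}^{-b})$ on $|E|\le e_i$. Recall that $e_i\ge\exp(-Ct_i^{-a})$ and $a<b$. The Schwarz lemma, applied to each of these functions, gives for $|E|\le e_j$
\begin{equation}\label{e:lip}
\|S_{n_j}(x,E)-S_{n_j}(x,0)\|\le\Big(\frac2{25}+\sum_{i>J}\frac{4\exp(-2t_{i-1}^{-b})}{e_i}\Big)|E|\le\frac{|E|}{10}.
\end{equation}

Write $h_i(x)=S_{n_i}(x,0)$. Put $f_j=0$ if $j\notin\cJ$, and
$$f_j(x)=\frac{S_{N_j}(x,E_j)-h_j(x)}{E_j}\qquad\text{if }j\in\cJ.$$
In the second case $E_j\le e_j$, and $N_j$ is $j$-admissible by \eqref{e:Nj}. So $(\mathrm A_j)$ and \eqref{e:lip} give
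$$\|f_j\|_x\le\frac1{10}+\frac{2e^{-2n_j}}{E_j}\le\frac14.$$
On $\Omega_j$ we now define
\begin{equation}\label{e:v}
v=\varphi_j+h_j+\chi_j(h_{j+1}-h_j),\qquad
\varphi_j=E_j\exp(-t_j^{-a}\chi_j)(1+\psi_jf_j).
\end{equation}
Near the outer boundary of $\Omega_j$ this equals $E_j+h_j$, and near the inner boundary it equals $E_{j+1}+h_{j+1}$. Also $E_J+h_J=100$. So the pieces fit together smoothly.

\smallskip
\emph{Step 3.} We prove $(\mathrm B_j)$. Let $x\in\Omega_j$. By Lemma \ref{L:jets},
$$\|(1+\psi_jf_j)^{-1}\|_x\le\sum_{p\ge0}4^{-p}\|\psi_j^p\|_x\le2K_j,$$
and therefore
\begin{equation}\label{e:phi}
\|\varphi_j\|_x\le2K_j^2E_j,\qquad\|\varphi_j^{-1}\|_x\le2K_j^2/E_{j+1}.
\end{equation}
By $(\mathrm A_{j+1})$ and the inequalities $a'<a<b$,
\begin{equation}\label{e:corr}
\|\chi_j(h_{j+1}-h_j)\|_x\le4K_j\exp(-2t_j^{-b})\le E_{j+2}.
\end{equation}

Let $|E|\le E_{j+2}$. The Schur complement at the central site of $W=[-n_j,n_j]$ is the jet at $x$ of
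$$\Delta=v-E-S_{n_j}(\cdot,E).$$
By \eqref{e:lip}, \eqref{e:v} and \eqref{e:corr}, $\|\Delta-\varphi_j\|_x\le3E_{j+2}$. Hence
$$\|\Delta-\varphi_j\|_x\,\|\varphi_j^{-1}\|_x\le6K_j^2\exp(-t_{j+1}^{-a})\le\tfrac12.$$
So $\Delta$ is invertible in $\cB$, and $\|\Delta^{-1}\|_x\le\exp(Ct_j^{-a})$. It follows that $W$ is invertible. With $I_+=[1,n_j]$ and $I_-=[-n_j,-1]$, block inversion gives
$$\tau(W)=\frac{\tau(I_-)\tau(I_+)}\Delta,\qquad g^\pm(W)=g^\pm(I_\pm)+\frac{\tau(I_\pm)^2}\Delta.$$
By $(\mathrm A_j)$, each fraction has norm at most $\exp(-2\gamma_jn_j+Ct_j^{-a})$. Since $n_j\ge t_j^{-b}$ and $\gamma_j-\gamma_{j+1}=1/(j^2+j)$, this is at most $\frac12\exp(-\gamma_{j+1}(2n_j+1))$. This proves $(\mathrm B_j)$ and completes the induction.

\smallskip
\emph{Step 4.} The function $v$ is now defined, real and smooth on $\T^d\setminus\{0\}$. By \eqref{e:phi} and \eqref{e:corr},
$$\sup_{x\in\Omega_j}\|v-h_j\|_x\le2K_j^2E_j+E_{j+2}\longrightarrow0,$$
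because $E_j\le100\exp(-t_{j-1}^{-a})$ for $j>J$, and $a'<a$. Moreover, $\|h_j\|_x\le1/25$ on the whole ball $\ds x\le4t_j$. Thus $\sup_{x\ne0}\|v\|_x<\infty$, and each derivative of $h_j$ is Lipschitz on that ball, uniformly in $j$. The jets of $h_j$ at $0$ form a Cauchy sequence in $\cB$, by $(\mathrm A_{j+1})$. Hence every derivative of $v$ has a limit at $0$, and $v$ extends to a function in $G^s(\T^d)$.

For $j\in\cJ$, let $Y_j\subset\Omega_j$ be a ball of radius $ct_j$ on which $\psi_j=1$. Assertion (1) follows from \eqref{e:Nj}. On $Y_j$ we have $\chi_j=0$, so \eqref{e:v} becomes
\begin{equation}\label{e:plateau}
v(x)=E_j+S_{N_j}(x,E_j).
\end{equation}
Fix $x\in Y_j$. Let $G_+$ and $G_-$ be the inverses of the restrictions of $H_x-E_j$ to $[1,N_j]$ and $[-N_j,-1]$. Put $\xi_0=1$, $\xi_{\pm k}=G_\pm(\pm k,\pm1)$ for $1\le k\le N_j$, and $\xi_k=0$ for $|k|>N_j$. The equation $(H_x\xi)_k=E_j\xi_k$ holds for $0<|k|\le N_j$ by the definition of $G_\pm$, and for $k=0$ by \eqref{e:plateau}. Finally, $|\xi_{\pm N_j}|\le e^{-N_j}$ by the bound for $\tau$ in $(\mathrm A_j)$. This proves (2).
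\end{proof}

\noindent{\bf Final remark.} The scalar cocycle $f(x)=\exp(-|x|^{-a})$ illustrates why the endpoint falls on the side of continuity. Near $0$ it belongs to $G^{1+1/a}$, and $\log f$ is integrable exactly when $a<d$. This is the inequality that leaves room for the exponent $b$ in Section \ref{S:ex}. We have not determined what happens in the Denjoy--Carleman classes that lie strictly between $G^{1+1/d}$ and all the larger Gevrey classes.

\begin{thebibliography}{GWYZ}
\bibitem[AJS]{AJS} A. Avila, S. Jitomirskaya and C. Sadel, \emph{Complex one-frequency cocycles}, J. Eur. Math. Soc. 16 (2014).
\bibitem[AK]{AK} A. Avila and R. Krikorian, \emph{Reducibility or nonuniform hyperbolicity for quasiperiodic Schr\"odinger cocycles}, Ann. of Math. 164 (2006).
\bibitem[B]{B} J. Bourgain, \emph{Positivity and continuity of the Lyapounov exponent for shifts on $\T^d$ with arbitrary frequency vector and real analytic potential}, J. Anal. Math. 96 (2005).
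\bibitem[BGS]{BGS} J. Bourgain, M. Goldstein and W. Schlag, \emph{Anderson localization for Schr\"odinger operators on $\Z$ with potentials given by the skew-shift}, Comm. Math. Phys. 220 (2001).
\bibitem[BJ]{BJ} J. Bourgain and S. Jitomirskaya, \emph{Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential}, J. Stat. Phys. 108 (2002).
\bibitem[Ca]{Ca} J. W. S. Cassels, \emph{An Introduction to Diophantine Approximation}, Cambridge Univ. Press, 1957.
\bibitem[CGYZ]{CGYZ} H. Cheng, L. Ge, J. You and Q. Zhou, \emph{Global rigidity for ultra-differentiable quasiperiodic cocycles and its spectral applications}, Adv. Math. 409 (2022).
\bibitem[CLP]{CLP} D. Coman, N. Levenberg and E. A. Poletsky, \emph{Quasianalyticity and pluripolarity}, J. Amer. Math. Soc. 18 (2005).
\bibitem[Cr]{Cr} W. Craig, \emph{Pure point spectrum for discrete almost periodic Schr\"odinger operators}, Comm. Math. Phys. 88 (1983).
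\bibitem[CS]{CS} W. Craig and B. Simon, \emph{Log H\"older continuity of the integrated density of states for stochastic Jacobi matrices}, Comm. Math. Phys. 90 (1983).
\bibitem[DGK]{DGK} D. Damanik, Z. Gan and H. Kr\"uger, \emph{Limit-periodic Schr\"odinger operators with a discontinuous Lyapunov exponent}, J. Funct. Anal. 279 (2020).
\bibitem[DK]{DK} P. Duarte and S. Klein, \emph{Lyapunov Exponents of Linear Cocycles: Continuity via Large Deviations}, Atlantis Press, 2016.
\bibitem[FSW]{FSW} J. Fr\"ohlich, T. Spencer and P. Wittwer, \emph{Localization for a class of one dimensional quasi-periodic Schr\"odinger operators}, Comm. Math. Phys. 132 (1990).
\bibitem[F]{F} A. Furman, \emph{On the multiplicative ergodic theorem for uniquely ergodic systems}, Ann. Inst. H. Poincar\'e Probab. Statist. 33 (1997).
\bibitem[GWYZ]{GWYZ} L. Ge, Y. Wang, J. You and X. Zhao, \emph{Transition space for the continuity of the Lyapunov exponent of quasiperiodic Schr\"odinger cocycles}, arXiv preprint (2021).
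\bibitem[GS]{GS} M. Goldstein and W. Schlag, \emph{H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions}, Ann. of Math. 154 (2001).
\bibitem[J]{J} R. Johnson, \emph{Lyapounov numbers for the almost periodic Schr\"odinger equation}, Illinois J. Math. 28 (1984).
\bibitem[K1]{K1} S. Klein, \emph{Anderson localization for the discrete one-dimensional quasi-periodic Schr\"odinger operator with potential defined by a Gevrey-class function}, J. Funct. Anal. 218 (2005).
\bibitem[K2]{K2} S. Klein, \emph{Localization for quasiperiodic Schr\"odinger operators with multivariable Gevrey potential functions}, J. Spectr. Theory 4 (2014).
\bibitem[KG]{KG} H. Kr\"uger and Z. Gan, \emph{Optimality of log H\"older continuity of the integrated density of states}, Math. Nachr. 284 (2011).
\bibitem[WY]{WY} Y. Wang and J. You, \emph{Examples of discontinuity of Lyapunov exponent in smooth quasiperiodic cocycles}, Duke Math. J. 162 (2013).
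\bibitem[Y]{Y} L.-S. Young, \emph{Lyapunov exponents for some quasi-periodic cocycles}, Ergodic Theory Dynam. Systems 17 (1997).
\end{thebibliography}
\end{document}
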